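\documentclass[a4paper,11pt]{article}
\usepackage{amsfonts,amssymb,amsthm,amsmath}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{example}{Example}[section]
\numberwithin{equation}{section}

\newcommand{\db}{\bar\partial}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\supp}{supp}

\title{\textbf{Local Morse inequalities and the index of complex Hessians}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For closed $(1,1)$-forms on an arbitrary compact complex manifold, we prove a local form of the strong holomorphic Morse inequalities in every degree. Its error term is integrated only over the support of the change of potential. We deduce that the index of a measurable closed $(1,1)$-form cannot skip a value, provided the form and its inverse are sufficiently integrable. In particular, a bounded complex Hessian whose determinant is bounded below by a positive constant has constant index. This is the complex version of a conjecture of \v{S}ver\'ak, and it contains the real version.
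\end{abstract}

\tableofcontents

\section{Introduction}

Throughout, complex manifolds are connected and of dimension $n\geq 2$, and $dd^c=\frac{i}{2\pi}\partial\db$. The index of a real $(1,1)$-form $\theta$ at a point is its number of negative eigenvalues. Let $X(\theta,j)$ be the set where $\theta$ is non-degenerate of index $j$, and let $X(\theta,\leq q)=\bigcup_{j\leq q}X(\theta,j)$. The Morse densities of $\theta$ are
$$
\mu_j(\theta):=(-1)^j\,\one_{X(\theta,j)}\,\theta^n\geq 0,\qquad
\sigma_q(\theta):=\sum_{j=0}^q(-1)^{q-j}\mu_j(\theta)=(-1)^q\,\one_{X(\theta,\leq q)}\,\theta^n .
$$

Let $X$ be compact, and let $NS_{\mathbb R}(X)\subseteq H^{1,1}_{BC}(X,\mathbb R)$ be the real span of the Chern classes of holomorphic line bundles. Suppose that the class of a smooth closed form $\theta$ lies in $NS_{\mathbb R}(X)$. Then Demailly's strong Morse inequalities in degrees $q$ and $q+1$ (see \cite{Dem85}) give
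\begin{equation}\label{eq global}
\int_X\sigma_q(\theta+dd^cv)\geq\int_X\sigma_q(\theta)-\int_X\mu_{q+1}(\theta)
\end{equation}
for every smooth real function $v$. For an arbitrary Bott--Chern class, the case $q=0$ of \eqref{eq global} is predicted by the conjecture on transcendental Morse inequalities (see Conjecture 10.1 of \cite{BDPP13}). Liu, Ma, Marinescu and Qin \cite{LMMQ26} proved this case on projective manifolds and, under a non-vanishing hypothesis, on compact K\"ahler manifolds.

Our first result is a local form of \eqref{eq global}. It needs no assumption on $X$, and its error term sees only the support of $v$.

\begin{theorem}\label{thm morse}
Let $X$ be an $n$-dimensional compact complex manifold, let $\theta$ be a smooth closed real $(1,1)$-form, and let $v\geq 0$ be a smooth function. Assume that $\theta=\theta_0+dd^c\varphi$ on a neighbourhood of $\supp v$, where $\varphi$ is smooth on that neighbourhood and $\theta_0$ is a smooth representative of a class in $NS_{\mathbb R}(X)$. Then for $0\leq q\leq n-1$ we have
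$$
\int_X\sigma_q(\theta+dd^cv)\geq\int_X\sigma_q(\theta)-\int_{\supp v}\mu_{q+1}(\theta).
$$
In particular, this holds for every smooth closed real $(1,1)$-form $\theta$ when $\supp v$ lies in a coordinate ball.
\end{theorem}

\begin{remark}
We do not prove \eqref{eq global} for arbitrary $\theta$ and $v$, so the conjecture of \cite{BDPP13} is not settled here. To our knowledge, the localized error term is new even for the trivial line bundle. It is what the application below requires.
\end{remark}

The densities $\mu_j$ have real counterparts in the calculus of variations. \v{S}ver\'ak \cite{Sve92} showed that the function equal to $|\det A|$ on real symmetric matrices of index $j$, and to zero elsewhere, is quasiconvex. He also conjectured that if $u\in W^{2,\infty}$ satisfies $\det D^2u\geq\delta>0$ almost everywhere on a domain of $\mathbb R^n$, then the index of $D^2u$ is constant. The difficulty is that $D^2u$ is only measurable, so it could jump from index $j$ to index $j+2$ without ever degenerating. Guerra and Tione \cite{GT25} proved the conjecture by studying $\nabla u$ as a quasiregular mapping.

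The same question arises for the complex Monge--Amp\`ere equation. That approach is then unavailable, since the complex Hessian does not control the Jacobian of $\nabla u$: one may add any pluriharmonic function to $u$. We have not seen the complex question treated in the literature, and Theorem \ref{thm morse} allows us to answer it. In local coordinates we identify a real $(1,1)$-form with a Hermitian matrix, and $|\cdot|$ denotes the operator norm.

\begin{theorem}\label{thm index}
Let $U\subseteq\mathbb C^n$ be a domain, and let $\theta$ be a closed real $(1,1)$-current on $U$ with $L^n_{loc}$ coefficients. Assume that $\theta$ is non-degenerate almost everywhere and that
\begin{equation}\label{eq hypothesis}
|\theta^{-1}|^{2n-1}\,|\det\theta|\in L^1_{loc}(U).
\end{equation}
Then the integers $j$ for which $X(\theta,j)$ has positive measure are consecutive. In particular, if $\det\theta$ has constant sign almost everywhere, then the index of $\theta$ is constant almost everywhere.
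\end{theorem}

Hypothesis \eqref{eq hypothesis} holds when $\theta^{-1}$ is bounded. It also covers the following situation.

\begin{corollary}\label{cor local}
Let $U\subseteq\mathbb C^n$ be a domain, let $p=(n-1)(2n-1)$, and let $u\in W^{2,p}_{loc}(U)$ be a real function with $\det(u_{j\bar k})\geq\delta>0$ almost everywhere. Then the index of $(u_{j\bar k})$ is constant almost everywhere. In particular, $u$ is plurisubharmonic as soon as $(u_{j\bar k})$ is positive on a set of positive measure. The index is likewise constant for the real Hessian of a function $u\in W^{2,p}_{loc}$ on a domain of $\mathbb R^n$ with $\det D^2u\geq\delta$.
\end{corollary}

The last assertion gives a new proof of \v{S}ver\'ak's conjecture, which does not use the theory of quasiregular mappings. On a compact manifold we find that the positivity condition in the Monge--Amp\`ere equation is automatic, even for solutions which are not of class $C^2$.

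\begin{corollary}\label{cor compact}
Let $(X,\omega)$ be a compact Hermitian manifold. Let $u$ be an integrable real function such that $dd^cu$ has bounded coefficients and $(\omega+dd^cu)^n\geq\delta\omega^n$ almost everywhere, for some $\delta>0$. Then $\omega+dd^cu>0$ almost everywhere.
\end{corollary}

The proof of Theorem \ref{thm morse} compares the small eigenvalues of the Kodaira Laplacians for two metrics $h$ and $he^{-v}$. A non-negative weight decreases all norms and changes nothing where it vanishes. This fact is already used in \cite{LMMQ26} to prove the comparison for $q=0$. The additional step here is to bound the distance from a form to $\ker\db$ by pairing it with a co-exact form supported in $\{v=0\}$. This works in every degree, and it localizes the error.

For Theorem \ref{thm index}, suppose that the index $q+1$ does not occur. Then the integral of $\sigma_q(\theta+dd^cv)$ is, up to a small error, both monotone and polynomial in $v$. This controls the coefficient of top degree, which is the Laplacian of the indicator function of $X(\theta,\leq q)$.

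\section{Localizing the Morse inequalities}

\subsection{Technical preliminaries}

\subsubsection{Continuity of the Morse densities}

\begin{lemma}\label{lemma continuity}
If $\theta_\nu\to\theta$ in $L^n$ on a measurable set, then $\mu_j(\theta_\nu)\to\mu_j(\theta)$ in $L^1$ on that set.
\end{lemma}

\begin{proof}
Consider the function on Hermitian matrices equal to $|\det A|$ if $A$ is non-degenerate of index $j$, and to zero otherwise. It is bounded by $|A|^n$. It is continuous, because the index is locally constant where $\det A\neq 0$. Every subsequence of $\theta_\nu$ has a further subsequence which converges almost everywhere and is dominated by an $L^n$ function. Hence the lemma follows from dominated convergence.
\end{proof}

\subsubsection{Counting small eigenvalues}

Fix a Hermitian metric on the compact complex manifold $X$. Let $(L,h)$ be a holomorphic Hermitian line bundle with $c_1(L,h)=\theta$. On $L^k$-valued $(0,j)$-forms we consider the quadratic form of the Kodaira Laplacian $\Box$,
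$$Q(f)=\|\db f\|^2+\|\db^*f\|^2.$$
Let $\Omega$ be either $X$ or an open subset with smooth boundary. We denote by $N_j(\Omega,k,\lambda)$ the number of eigenvalues of $Q$ on $\Omega$, with Dirichlet boundary condition, which are at most $k\lambda$. We use the following consequence of Demailly's spectral asymptotics. For the formulation on open subsets, see also Section 3.2 of \cite{MM07}.

\begin{theorem}[see \cite{Dem85}]\label{thm demailly}
With the above notation,
$$
\lim_{\lambda\to0^+}\ \limsup_{k\to\infty}\ \Big|\frac{n!}{k^n}N_j(\Omega,k,\lambda)-\int_\Omega\mu_j(\theta)\Big|=0.
$$
\end{theorem}

Let $R_j(k,\lambda)$ be the span of the eigenforms of $\Box$ on $X$ of type $(0,j)$ which are orthogonal to $\ker\db$ and have eigenvalue at most $k\lambda$. Put $r_j(k,\lambda)=\dim R_j(k,\lambda)$ and $r_{-1}=0$. By the Hodge decomposition,
$$N_j(X,k,\lambda)=h^j(X,L^k)+r_j(k,\lambda)+r_{j-1}(k,\lambda).$$
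Taking alternating sums, we get
\begin{equation}\label{eq alternating}
\sum_{j=0}^q(-1)^{q-j}N_j(X,k,\lambda)=r_q(k,\lambda)+\sum_{j=0}^q(-1)^{q-j}h^j(X,L^k).
\end{equation}

\subsection{Comparison of two metrics}

Let $v\geq0$ be smooth. We mark with a prime the objects attached to the metric $he^{-v}$, whose Chern form is $\theta+dd^cv$. Thus $\|f\|'^2=\int_X|f|^2e^{-kv}\,dV$.

\begin{proposition}\label{prop comparison}
Let $\Omega$ be as above and contain $\supp v$. Let $\lambda>0$ and $0\leq q\leq n-1$. Then for all sufficiently large $k$ we have
$$r_q'(k,12\lambda)\geq r_q(k,\lambda)-N_{q+1}(\Omega,k,12\lambda).$$
\end{proposition}

\begin{proof}
Choose $\chi\in C_c^\infty(\Omega)$ with $0\leq\chi\leq1$ and $\chi=1$ near $\supp v$, and put $\tau=1-\chi$. For $s\in R_q(k,\lambda)$ write $f=\db s$. The map $s\mapsto f$ is injective. The form $f$ is a sum of eigenforms with eigenvalues at most $k\lambda$, so
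$$\db f=0,\qquad \|\db^*f\|^2\leq k\lambda\|f\|^2.$$
The commutators of $\db$ and $\db^*$ with $\chi$ are operators of order zero, bounded independently of $k$. Hence, for $k$ large,
\begin{equation}\label{eq cutoff}
\max\{Q(\chi f),\,Q(\tau f)\}\leq(2k\lambda+C)\|f\|^2\leq3k\lambda\|f\|^2.
\end{equation}

Let $S\subseteq R_q(k,\lambda)$ be the subspace of those $s$ for which $\chi f$ is orthogonal to all Dirichlet eigenforms on $\Omega$ with eigenvalue at most $12k\lambda$. Then
$$\dim S\geq r_q(k,\lambda)-N_{q+1}(\Omega,k,12\lambda).$$
For $s\in S$ we have $12k\lambda\|\chi f\|^2\leq Q(\chi f)$. So \eqref{eq cutoff} gives $\|\chi f\|\leq\frac12\|f\|$, and therefore
\begin{equation}\label{eq outside}
\langle f,\tau f\rangle=\|f\|^2-\langle f,\chi f\rangle\geq\tfrac12\|f\|^2.
\end{equation}

Next let $s'$ be the component of $s$ orthogonal to $\ker\db$ for the primed metric. It is smooth, it depends linearly on $s$, and $\db s'=f$. We pair it with
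$$z:=\db^*(\tau f),$$
where the adjoint is taken for the original metric. By \eqref{eq cutoff} we have $\|z\|^2\leq3k\lambda\|f\|^2$. The form $z$ is supported in $\{v=0\}$, where the two metrics agree. Together with \eqref{eq outside}, this yields
$$
\tfrac12\|f\|^2\leq\langle\db s',\tau f\rangle=\langle s',z\rangle\leq\|s'\|'\,\|z\|\leq\sqrt{3k\lambda}\,\|s'\|'\,\|f\|.
$$
Since $v\geq0$, we conclude that
$$\|\db s'\|'^2\leq\|f\|^2\leq12k\lambda\,\|s'\|'^2.$$
The map $s\mapsto s'$ is injective on $S$, and $Q'(s')=\|\db s'\|'^2$. The min-max principle on the primed orthogonal complement of $\ker\db$ now gives $r_q'(k,12\lambda)\geq\dim S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm morse}]
We first consider the case $\theta=c_1(L,h)$. The numbers $h^j(X,L^k)$ do not depend on the metric. Hence \eqref{eq alternating} and Proposition \ref{prop comparison} give, for $k$ large,
$$
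\sum_{j=0}^q(-1)^{q-j}N'_j(X,k,12\lambda)\geq\sum_{j=0}^q(-1)^{q-j}N_j(X,k,\lambda)-N_{q+1}(\Omega,k,12\lambda).
$$
Multiply by $n!/k^n$, let $k\to\infty$, and then let $\lambda\to0$. By Theorem \ref{thm demailly},
$$\int_X\sigma_q(\theta+dd^cv)\geq\int_X\sigma_q(\theta)-\int_\Omega\mu_{q+1}(\theta).$$
Letting $\Omega$ decrease to $\supp v$ proves this case.

In general, the inequality to be proved can be written as
$$\int_{\supp v}\big(\sigma_q(\theta+dd^cv)-\sigma_q(\theta)+\mu_{q+1}(\theta)\big)\geq0,$$
so it involves $\theta$ only on $\supp v$. After multiplying $\varphi$ by a cut-off function, we may thus assume that
$$\theta=\sum_i a_i\,c_1(L_i,h_i)+dd^c\psi$$
on all of $X$, with $a_i\in\mathbb R$ and $\psi$ smooth. By Lemma \ref{lemma continuity} we may take the $a_i$ rational. Multiplying $\theta$ and $v$ by a common denominator brings us back to the first case.
\end{proof}

We will apply the theorem in the following form.

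\begin{corollary}\label{cor rough}
Let $B\subset\mathbb C^n$ be a ball, and let $\theta$ be a closed real $(1,1)$-current with $L^n$ coefficients on a neighbourhood of $\overline B$. Then for $0\leq q\leq n-1$ and every non-negative $v\in C_c^\infty(B)$ we have
$$\int_B\sigma_q(\theta+dd^cv)\geq\int_B\sigma_q(\theta)-\int_B\mu_{q+1}(\theta).$$
\end{corollary}

\begin{proof}
By convolution and Lemma \ref{lemma continuity}, we may assume that $\theta$ is smooth. Then $\theta=dd^c\varphi$ on $B$. Regard $B$ as an open subset of a complex torus, and take $\chi\in C_c^\infty(B)$ equal to $1$ near $\supp v$. It suffices to apply Theorem \ref{thm morse} to the form $dd^c(\chi\varphi)$ on the torus.
\end{proof}

\section{The index of a closed (1,1)-form}

\subsection{A criterion for constancy}

The next lemma is an elementary variant of the criteria of Bourgain, Brezis and Mironescu for a function to be constant (see \cite{Bre02}).

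\begin{lemma}\label{lemma constant}
Let $B'\subset\mathbb R^m$ be a ball and let $E\subseteq\mathbb R^m$ be measurable. Put
$$
I(r):=\sup\Big\{\Big|\int_E\Delta g\,dx\Big|\ :\ g\in C_c^\infty(B'),\ |g|\leq r^2,\ |D^2g|\leq1\Big\}.
$$
If $I(r)=o(r)$ as $r\to0$, then $\one_E$ is constant almost everywhere on $B'$.
\end{lemma}

\begin{proof}
Let $\rho$ be a smooth radial function of integral one, positive on the open unit ball and zero outside it. For any function $\psi$ write $\psi_r(x)=r^{-m}\psi(x/r)$. The function $\rho_2-\rho$ is radial with integral zero, so its Newtonian potential $\psi$ is smooth and compactly supported. We have $\Delta(r^2\psi_r)=\rho_{2r}-\rho_r$.

Fix a compact set $K\subset B'$, and let $h$ be a measurable function vanishing outside $K$ with $|h|\leq1$. For $r$ small, $g=r^2\psi_r*h$ lies in $C_c^\infty(B')$. It satisfies $|g|\leq Cr^2$ and $|D^2g|\leq C$, where $C$ depends only on $\rho$. Moreover,
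$$\int_E\Delta g\,dx=\int h\,(\one_E*\rho_{2r}-\one_E*\rho_r)\,dx.$$
Taking the supremum over $h$, we get $\|\one_E*\rho_{2r}-\one_E*\rho_r\|_{L^1(K)}\leq C\,I(r)$. Summing over the radii $r/2,r/4,\dots$ gives
\begin{equation}\label{eq mollified}
\|\one_E-\one_E*\rho_r\|_{L^1(K)}=o(r).
\end{equation}

For fixed $x$, the difference $\one_E(x-y)-\one_E(x)$ does not change sign as $y$ varies. We also have $|\nabla\rho_{r/2}|\leq Cr^{-1}\rho_r$. Hence
\begin{align*}
|\nabla(\one_E*\rho_{r/2})(x)|
&=\Big|\int\nabla\rho_{r/2}(y)\big(\one_E(x-y)-\one_E(x)\big)\,dy\Big|\\
&\leq\frac Cr\int\rho_r(y)\,|\one_E(x-y)-\one_E(x)|\,dy\\
&=\frac Cr\,|\one_E*\rho_r(x)-\one_E(x)|.
\end{align*}
By \eqref{eq mollified}, the right-hand side tends to zero in $L^1(K)$. So the distributional gradient of $\one_E$ vanishes on $B'$.
\end{proof}

\subsection{The index cannot skip a value}

\begin{proof}[Proof of Theorem \ref{thm index}]
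Assume that $X(\theta,q+1)$ has measure zero for some $0\leq q\leq n-2$. We show that $X(\theta,\leq q)$ has zero or full measure in $U$. This gives the first assertion. The second one follows, because the sign of $\det\theta$ determines the parity of the index.

Fix concentric balls $B'\Subset B\Subset U$ and put $E=B\cap X(\theta,\leq q)$. Since $U$ is connected, it is enough to prove that $\one_E$ is constant almost everywhere on $B'$. Let $\omega_0=dd^c|z|^2$, and write all forms as matrices with respect to $\omega_0$. Below, $C$ denotes constants which depend only on $n$, $\theta$, $B$ and $B'$.

We first estimate the effect of a small perturbation on the index sets. For $t>0$ let
$$
Z_t=\{x\in B:\ t\,|\theta^{-1}(x)|\geq1\},\qquad
e(t)=\int_{Z_t}\big(1+t|\theta^{-1}|\big)^n\,|\det\theta|\,\omega_0^n.
$$
On $Z_t$ we have $(1+t|\theta^{-1}|)^n\leq2^n(t|\theta^{-1}|)^{2n-1}$, and the measure of $Z_t$ tends to zero with $t$. So \eqref{eq hypothesis} implies
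\begin{equation}\label{eq small error}
e(t)=o(t^{2n-1})\qquad\text{as } t\to0.
\end{equation}
Let $A$ be a real $(1,1)$-form with $|A|\leq t$ on $B$. Almost everywhere on $B\setminus Z_t$, the form $\theta+A$ is non-degenerate and has the same index as $\theta$. Almost everywhere on $B$ we have $|\det(\theta+A)|\leq(1+t|\theta^{-1}|)^n|\det\theta|$. It follows that
\begin{equation}\label{eq frozen}
\int_B\mu_{q+1}(\theta+A)\leq e(t),\qquad
\Big|\int_B\sigma_q(\theta+A)-(-1)^q\int_E(\theta+A)^n\Big|\leq e(t).
\end{equation}

Next, for $s\in\mathbb R$ and $v\in C_c^\infty(B)$, define
$$P(s,v):=(-1)^q\int_E\Big[(\theta+s\omega_0+dd^cv)^n-(\theta+s\omega_0)^n\Big].$$
Let $0\leq s\leq t$, and let $v_1\leq v_2$ be functions in $C_c^\infty(B)$ with $|dd^cv_i|\leq t$. We apply Corollary \ref{cor rough} to the closed form $\theta+s\omega_0+dd^cv_1$ and the function $v_2-v_1$. Using \eqref{eq frozen} with $2t$ in place of $t$, we obtain
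\begin{equation}\label{eq monotone}
P(s,v_1)\leq P(s,v_2)+3e(2t).
\end{equation}

Now fix a non-negative $\beta\in C_c^\infty(B)$ with $\beta=1$ on $B'$. Let $r>0$ be so small that $r^2|dd^c\beta|\leq1$, and let $0<t\leq1$. Take $g\in C_c^\infty(B')$ with $|g|\leq r^2$ and $|D^2g|\leq1$, so that $|dd^cg|\leq1$. For $a,b\in[0,1]$ we have
$$-tr^2\beta\leq b\,t\,g\leq tr^2\beta,$$
and the complex Hessians of these three functions are bounded by $t$. Expanding the product in the definition of $P$, and using $\theta\in L^n(B)$, we see that $|P(at,\pm tr^2\beta)|\leq Ctr^2$. Two applications of \eqref{eq monotone} then give
\begin{equation}\label{eq polynomial bound}
|P(at,btg)|\leq Ctr^2+3e(2t)\qquad\text{for all } a,b\in[0,1].
\end{equation}

The function $(a,b)\mapsto P(at,btg)$ is a polynomial of degree at most $n$. Its coefficients are therefore bounded by a dimensional constant times its supremum on $[0,1]^2$. The coefficient of $a^{n-1}b$ is
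$$(-1)^q\,n\,t^n\int_E\omega_0^{n-1}\wedge dd^cg,$$
which is a non-zero dimensional constant times $t^n\int_E\Delta g\,dx$. In the notation of Lemma \ref{lemma constant}, \eqref{eq polynomial bound} thus yields
$$I(r)\leq C\big(r^2t^{1-n}+t^{-n}e(2t)\big).$$
Fix $\kappa>0$ and choose $t$ by $t^{n-1}=\kappa r$. The first term in the bracket equals $r/\kappa$. By \eqref{eq small error}, the second one is $o(t^{n-1})=o(r)$. Hence
$$\limsup_{r\to0}\frac{I(r)}r\leq\frac C\kappa.$$
Since $\kappa$ is arbitrary, we have $I(r)=o(r)$, and Lemma \ref{lemma constant} finishes the proof.
\end{proof}

\begin{remark}
Consecutive indices can occur together. With $x_1=\operatorname{Re}z_1$, the function $x_1|x_1|+\sum_{j\geq2}|z_j|^2$ has a bounded complex Hessian with bounded inverse. Its index is $0$ for $x_1>0$ and $1$ for $x_1<0$.
\end{remark}

\subsection{Relation with Monge--Amp\`ere equations}

\begin{proof}[Proof of Corollary \ref{cor local}]
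An invertible Hermitian matrix $A$ satisfies $|A^{-1}|\leq|A|^{n-1}/|\det A|$. If $\det A\geq\delta$, this gives
$$|A^{-1}|^{2n-1}\det A\leq\delta^{2-2n}|A|^{p}.$$
Since $p\geq n$, Theorem \ref{thm index} applies to $\theta=dd^cu$.

For a function $u$ on a domain $D\subseteq\mathbb R^n$, apply the complex case to $z\mapsto u(\operatorname{Re}z)$ on $D+i\mathbb R^n$. Its complex Hessian is $\frac14D^2u$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor compact}]
The form $\eta=\omega+dd^cu$ is bounded and its determinant is bounded below by a positive constant. So its eigenvalues are bounded away from zero. Take a coordinate ball centred at a point $x$, and let $\omega_x$ be the constant form equal to $\omega$ at $x$. If the ball is small enough, then the closed form $\omega_x+dd^cu$ has bounded inverse and has the same index as $\eta$ almost everywhere. In particular its determinant is positive, so by Theorem \ref{thm index} this index is constant on the ball. As $X$ is connected, the index of $\eta$ is constant almost everywhere on $X$.

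It remains to find a set of positive measure on which $\eta>0$. We use the argument behind Bony's maximum principle (see \cite{Bon67}). In local coordinates $\Delta u$ is bounded, so $u\in W^{2,p}$ for all $p<\infty$, and we may take $u\in C^1$. Choose a coordinate ball $B$ centred at a minimum point of $u$, and $\varepsilon>0$ with $\omega-\varepsilon\,dd^c|z|^2>0$ on $\overline B$. The function $w=u+\varepsilon|z|^2$ attains its minimum over $\overline B$ only at the centre.

Let $\Gamma$ be the set of points of $B$ at which the tangent plane of $w$ lies below the graph of $w$ over $\overline B$. For every small linear function $\ell$, the function $w-\ell$ attains its minimum in $B$. Hence $\nabla w(\Gamma)$ contains a neighbourhood of $0$. Since $\nabla w\in W^{1,p}$ with $p>2n$, this map sends null sets to null sets and is differentiable almost everywhere. So $\Gamma$ has positive measure, and $D^2w\geq0$ almost everywhere on $\Gamma$. At such points $\eta\geq\omega-\varepsilon\,dd^c|z|^2>0$.
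\end{proof}

\section{Further discussions}

\subsection{The optimal exponent}

Theorem \ref{thm index} needs some control of $\theta^{-1}$, even for forms with polynomial coefficients.

\begin{example}
Let $N\geq3$ be odd. On $\{(x,y)\in\mathbb R\times\mathbb R^{n-1}:|x|<1,\ |y|<1/2\}$ consider $u(x,y)=x^N(1+|y|^2)$. The Hessian of $u$ in the variables $y$ is $2x^N\,\mathrm{Id}$, and its Schur complement in $D^2u$ is
$$Nx^{N-2}\big((N-1)-(N+1)|y|^2\big).$$
Thus $D^2u$ has index $0$ for $x>0$ and index $n$ for $x<0$. Moreover, $|\det D^2u|$ is comparable to $|x|^{nN-2}$, and $|(D^2u)^{-1}|$ is comparable to $|x|^{-N}$. Hence $|(D^2u)^{-1}|^s\,|\det D^2u|$ is integrable whenever $(n-s)N>1$.

Passing to $u(\operatorname{Re}z)$ and taking $N$ large, we see that the exponent $2n-1$ in \eqref{eq hypothesis} cannot be replaced by any $s<n$.
\end{example}

So the optimal exponent lies between $n$ and $2n-1$. \emph{We do not know whether the exponent $n$ is sufficient.} It would make the hypothesis invariant under scaling of $\theta$. It would also cover all forms with $0<|\theta|^n\leq K\det\theta$, which are the complex counterparts of the quasiregular gradients of \cite{GT25}.

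\subsection{Towards the global inequality}

After adding a constant, any smooth function on a compact complex manifold is a finite sum of non-negative functions supported in coordinate balls. Theorem \ref{thm morse} applies to each summand, whatever the class of $\theta$. However, the resulting inequalities do not add up to \eqref{eq global}. The error at each step involves the index $q+1$ set of an intermediate form, and we cannot bound it in terms of $\theta$ alone. \emph{We do not know whether \eqref{eq global} holds for every Bott--Chern class on every compact complex manifold.}

\end{document}
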